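\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\vu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vn}{{\bf n}}
\newcommand{\rr}{{\bf r}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}

\begin{document}
\title{Contactless rebound of rigid discs in a compressible viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
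\maketitle

\begin{abstract}
We consider rigid discs moving freely in a planar isentropic Navier--Stokes fluid with no-slip conditions and adiabatic exponent $\gamma>3/2$. Let the Mach number $\ep$ be small and let the masses, of order $M$, be a large multiple of $\ep^{-1/2}$. We prove that, in every finite energy weak solution, a disc thrown at the wall or at another disc bounces back without touching it. For $\gamma<2$ the rebound is asymptotically elastic, which gives a derivation of hard disc dynamics from the Navier--Stokes system. For $\gamma>2$ the restitution coefficient stays away from $0$ and $1$. For $\gamma>11/2$ contact is excluded at a fixed small Mach number for arbitrarily large masses, and the minimal distance is of order $M^{-2}$. The mass scale $\ep^{-1/2}$ is sharp.
\end{abstract}

\section{Introduction}

We consider $N$ rigid discs $B_1(t),\dots,B_N(t)$ in a bounded smooth container $\Omega\subset\R^2$. The moving domain $\Omega_t=\Omega\setminus\bigcup_k\overline{B_k(t)}$ is filled with a fluid whose density $\vr$ and velocity $\vu$ satisfy
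\begin{align}
&\de_t\vr+\dv(\vr\vu)=0,\label{CE}\\
&\de_t(\vr\vu)+\dv(\vr\vu\otimes\vu)+\nabla p=\dv\St(\nabla\vu),\qquad p=\ep^{-2}\vr^\gamma .\label{ME}
\end{align}
Here $\ep$ is the Mach number, $\gamma>3/2$, and
\[
\St(\nabla\vu)=\mu(\nabla\vu+\nabla^t\vu-\dv\vu\,\mathbb I)+\zeta\,\dv\vu\,\mathbb I,\qquad \mu>0,\quad\zeta\ge0 .
\]
The configuration $q\in\R^{3N}$ consists of the centres $c_k$ and the angles of the discs. A vector $\xi=(\ell_k,\omega_k)_k\in\R^{3N}$ defines the rigid velocities $\rr_k[\xi]=\ell_k+\omega_k(x-c_k)^\perp$. We treat the exterior of $\Omega$ as one more solid $B_0$, with $\rr_0=0$. The system is closed by the no-slip condition and Newton's laws:
\begin{align}
&\vu=\rr_k[\dot q]\quad\text{on }\de B_k,\quad k=0,\dots,N,\label{BC}\\
&M\,\MM\ddot q\cdot\xi=\sum_{k\ge1}\int_{\de B_k}(\St-p\mathbb I)\vn_k\cdot\rr_k[\xi]\qquad\text{for all }\xi .\label{NL}
\end{align}
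The normal $\vn_k$ points into the fluid. The masses and moments of inertia are the entries of $M\MM$, where $\MM$ is a fixed positive diagonal matrix and $M$ is a parameter.

On a fixed domain, global weak solutions of \eqref{CE}--\eqref{ME} were constructed by Lions \cite{L} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. For a prescribed motion of the boundary, weak solutions were obtained in \cite{FNS}, and strong solutions in the $L_p-L_q$ class by Kreml, Ne\v casov\'a and Piasecki \cite{KNP}. For freely moving bodies we refer to \cite{DE,F} for weak solutions, to \cite{BG,HM} for strong solutions and to \cite{KNP2} for weak-strong uniqueness. These results either stop when the domain degenerates or, as in \cite{F}, do not decide whether it does.

In an incompressible fluid a disc or a ball cannot reach a flat wall in finite time, as shown by Hillairet \cite{H} and by Hillairet and Takahashi \cite{HT}. This leaves the question of how a body can bounce. Gravina, Schwarzacher, Sou\v cek and T\r uma \cite{GSST} studied rebound without contact, caused by the elasticity of the body, in a reduced model and numerically. Much less is known for compressible fluids, see the survey \cite{O}. Jin, Ne\v casov\'a, Oschmann and Roy \cite{JNOR} proved collision for sufficiently pointed $C^{1,\alpha}$ bodies when $\gamma>3$, and absence of collision for a smooth body under an additional control force. A conditional no-contact theorem for plates is given in \cite{BR}. The effect of compressibility on impacts has been studied within lubrication models, by asymptotic and numerical methods, in \cite{KS,GCK,BCC}. Our limit problem \eqref{Re}--\eqref{New} is a model of that kind. The stationary compressible Reynolds equation was derived from the Navier--Stokes system in \cite{CFJP}.

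Our aim is to show that the full system \eqref{CE}--\eqref{NL} produces rebound without contact, and to determine the impact law. To our knowledge, this has not been proved before for a Navier--Stokes fluid coupled to a solid. We assume no symmetry, no regularity beyond finite energy, and no pointwise bound on the density.

\subsection{Notation}

A configuration $q_*$ is a \emph{simple contact} if exactly one pair of solids $B_i,B_j$ touch, at exactly one point, and the width of the gap between them has second derivative $\kappa>0$ at that point. Near $q_*$ the signed distance $h(q)$ between these solids is smooth. We write $h(t)=h(q(t))$, $|\xi|_\MM^2=\MM\xi\cdot\xi$, and we define the reduced mass
\[
m_*=\big(\MM^{-1}\nabla h(q_*)\cdot\nabla h(q_*)\big)^{-1}.
\]
The energy of the fluid is
\[
E_f=\int_{\Omega_t}\Big(\frac12\vr|\vu|^2+\ep^{-2}\Pi(\vr)\Big),\qquad \Pi(\vr)=\frac{\vr^\gamma-1-\gamma(\vr-1)}{\gamma-1}.
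\]
We extend $\vr$ by zero and $\vu$ by $\rr_k[\dot q]$ to the solids, and $\|\nabla\vu\|$ is the norm in $L_2(\Omega)$. The letters $c,C$ denote positive constants, and $a\simeq b$ means $cb\le a\le Cb$.

\begin{Definition}
A weak solution consists of a Lipschitz function $q$, with first contact time $t_c\in(0,\infty]$, and of $0\le\vr\in L_\infty(0,t_c;L_\gamma)$ and $\vu\in L_2(0,t_c;H^1_0(\Omega))$, extended as above, with the following properties.

(i) For $b(\vr)=\vr$, and for all $b\in C^1$ with $b(0)=0$ and $b'$ compactly supported,
\begin{equation}\label{ren}
\de_tb(\vr)+\dv(b(\vr)\vu)=(b(\vr)-\vr b'(\vr))\dv\vu\quad\text{in }\mathcal D'((0,t_c)\times\R^2).
\end{equation}

(ii) For constant $\xi$ and Lipschitz $\varphi$ with $\varphi=\rr_k[\xi]$ on each $B_k(t)$,
\begin{equation}\label{weak}
\Big[M\MM\dot q\cdot\xi+\int\vr\vu\cdot\varphi\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(\vr\vu\cdot(\de_t+\vu\cdot\nabla)\varphi+p\,\dv\varphi-\St:\nabla\varphi\big)
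\end{equation}
for almost all $t_1<t_2$, including $t_1=0$.

(iii) For almost all $t$,
\begin{equation}\label{EI}
\frac M2|\dot q(t)|_\MM^2+E_f(t)+\mu\int_0^t\|\nabla\vu\|^2\le E_0:=\frac M2|\dot q(0)|_\MM^2+E_f(0).
\end{equation}
\end{Definition}

This is the planar version of the class constructed in \cite{F}. Lipschitz test functions are obtained from smooth ones by approximation. The function $\dot q$ is continuous before contact: in \eqref{weak} the term $\int\vr\vu\cdot\varphi$ can be made uniformly small by taking $\varphi$ supported close to the discs.

\subsection{Main results}

Fix a simple contact $q_*$ and a velocity $V$ with approach speed $U=-\nabla h(q_*)\cdot V>0$. Fix $t_*>0$ such that the free motion $q_*+(t-t_*)V$ has no contact for $0\le t<t_*$. We prescribe
\begin{equation}\label{IC}
q(0)=q_*-t_*V,\qquad\dot q(0)=V .
\end{equation}
The velocity after a frictionless impact with restitution coefficient $e$ is
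\[
V^e=V+(1+e)\,m_*U\,\MM^{-1}\nabla h(q_*).
\]
The first result gives the impact law.

\begin{Theorem}\label{t1}
Let $\gamma>3/2$. There are $S_0,c,C>0$ with the following property. Fix $S\ge S_0$ and take any sequence of weak solutions satisfying \eqref{IC} with
\begin{equation}\label{seq}
\ep\to0,\qquad M=S\ep^{-1/2},\qquad E_f(0)=o(M).
\end{equation}
Then there are a subsequence and $e\in(0,1)$ such that $q$ converges to the broken line which passes through $q_*$ at time $t_*$, with velocity $V$ before and $V^e$ after $t_*$. On every compact time interval preceding the second contact of this line, the convergence is uniform and the solutions have no contact for small $\ep$. The minimal gap is of exact order $\ep$. Moreover,
\[
\begin{array}{ll}
1-e\le CS^{-\min\{1/4,\,2-\gamma\}}&\text{if }3/2<\gamma<2,\\[2pt]
e\ge c/\log S&\text{if }\gamma=2,\\[2pt]
c\le e\le1-c&\text{if }\gamma>2 .
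\end{array}
\]
\end{Theorem}

For $\gamma<2$, and so for $\gamma=5/3$, we recover the dynamics of hard discs, that is, free motion with the reflection law $V\mapsto V^1$.

\begin{Theorem}\label{t2}
Let $3/2<\gamma<2$. Let $\bar q$ be a hard disc trajectory on $[0,t^\sharp]$ with finitely many contacts, all of them simple, with positive approach speed, and occurring in $(0,t^\sharp)$. For every $\eta>0$ and every sufficiently large $S$ there is $\ep_0>0$ such that the following holds. If $\ep\le\ep_0$ and $M=S\ep^{-1/2}$, every weak solution with $q(0)=\bar q(0)$, $\dot q(0)=\dot{\bar q}(0)$ and $E_f(0)\le\ep_0M$ has no contact on $[0,t^\sharp]$ and satisfies $|q-\bar q|\le\eta$ there.
\end{Theorem}

The next result has no upper bound on the mass. It covers the exponent $\gamma=7$ of Tait's law for water.

\begin{Theorem}\label{t3}
Let $\gamma>11/2$. There are $\ep_0,S_0,c>0$ and $t^\sharp>t_*$ such that, for all $\ep\le\ep_0$ and all $M\ge S_0\ep^{-1/2}$, every weak solution satisfying \eqref{IC} and $E_f(0)\le\ep^{-1/2}$ has no contact on $[0,t^\sharp]$, and
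\[
cM^{-2}\le\min_{[0,t^\sharp]}{\rm dist}(B_i,B_j)\le c^{-1}M^{-2},\qquad\dot h(t^\sharp)\ge c .
\]
\end{Theorem}

Finally, lighter discs lose almost all of the energy $\frac M2m_*U^2$ of their normal motion. Thus the scale $\ep^{-1/2}$ is sharp.

\begin{Theorem}\label{t4}
Let $\gamma>3/2$ and let $S>0$ be small. For any sequence satisfying \eqref{IC} and \eqref{seq} there are times $t_\ep<t_c$ with $t_\ep\to t_*$ and
\[
\liminf\frac\mu M\int_0^{t_\ep}\|\nabla\vu\|^2\ge(1-C\sqrt S)\,\frac{m_*U^2}2 .
\]
\end{Theorem}

\begin{Remark}
The exponents have a simple meaning. A trapped layer of gas in a gap of width $h$ stores an energy of order $h^{3/2-\gamma}$, and the fraction which leaks out while $h$ is halved is of order $h^{2-\gamma}$. Our results are planar and concern impacts with positive speed. They do not exclude a later contact after a slow approach, and we do not prove that $e$ is independent of the subsequence.
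\end{Remark}

The main difficulty is that weak solutions might develop vacuum, through which a disc could reach the wall. In Section 2 we estimate the force on the discs. In Section 3 we show that the density in the gap converges strongly to a solution of a compressible Reynolds equation. Section 4 is devoted to this equation: a minimum principle for the mass of a fluid column excludes vacuum and forces the rebound. Theorems \ref{t1}, \ref{t2} and \ref{t4} are proved in Section 5. In Section 6 we prove Theorem \ref{t3} by propagating the absence of vacuum through an unbounded number of scales.

\section{Momentum balance for the discs}

Let $q$ be a configuration without contact, close to $q_*$. Let $z(q)$ be the midpoint of the shortest segment from $B_j$ to $B_i$, and let $\vn(q)$ be its direction. In a small fixed neighbourhood $\mathcal O$ of the contact point put $H=d_i+d_j$, where $d_k={\rm dist}(\cdot,B_k)$. Elsewhere put $H=1$. In coordinates centred at $z(q)$, with second axis $\vn(q)$, we have
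\[
H\simeq h+x_1^2,\qquad|x_2|\le CH\qquad\text{in the fluid part of }\mathcal O .
\]
The two lemmas below hold also near a configuration without contact, with $h=H=1$. We start with the usual lubrication test field, cf.\ \cite{H,GVH}.

\begin{Lemma}\label{l:w}
For $|\xi|\le1$ there is a solenoidal field $\vw(q,x)$, locally Lipschitz in $(q,x)$ and equal to $\rr_k[\xi]$ on each $B_k$, such that in the fluid
\[
|\vw|\le CH^{-1/2},\qquad|\de_q\vw|\le CH^{-3/2},\qquad|\nabla\vw|\le C|\nabla h\cdot\xi|H^{-3/2}+CH^{-1}.
\]
\end{Lemma}

\begin{proof}
Take a partition of unity $\chi_0,\dots,\chi_N$ of class $C^{1,1}$ in $(q,x)$, with $\chi_k=1$ on $B_k$ and with bounded derivatives away from the contact point. Near that point choose
\[
\chi_i=1-\chi_j=\beta(d_j/H),\qquad\beta(s)=3s^2-2s^3 .
\]
Let $\nabla^\perp\psi_k=\rr_k[\xi]$ with $\psi_k(z(q))=0$, and put $\vw=\nabla^\perp\sum_k\chi_k\psi_k$. Near the contact point the sum equals $\psi_j+\chi_i(\psi_i-\psi_j)$. The estimates follow from $|\de_{q,x}^l\chi_i|\le CH^{-l}$ and $\psi_i-\psi_j=(\nabla h\cdot\xi)x_1+O(H)$.
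\end{proof}

In all applications $E_0\le CM$, so that $|\dot q|\le C$.

\begin{Lemma}\label{l:mom}
Let $t_2-t_1\le1$. Assume that on $[t_1,t_2]$ the configuration is close to $q_*$, that $h\ge\lambda$, and that
${\rm ess\,sup}\,E_f+\mu\int_{t_1}^{t_2}\|\nabla\vu\|^2\le\CW$.
For $0<\sigma\le1$ put $\Lambda=(\ep^2\CW)^{1/\gamma}$, $\nu=\frac12-\frac2\gamma$ and
\[
I=1+|\log\lambda|+\Lambda\lambda^{-3/(2\gamma)},\qquad
\Theta=\sigma^{1/2}+\sigma^{-3/2}(t_2-t_1)+\Lambda\max_{\lambda\le s\le\sigma}s^\nu ,
\]
the maximum being zero if $\sigma<\lambda$. Then
\begin{align}
&\Big|M\MM(\dot q(t_2)-\dot q(t_1))\cdot\xi+\int_{t_1}^{t_2}\!\!\int\St:\nabla\vw\Big|\le C\big(\Theta\CW+\sqrt{\CW I}+I\big),\label{mom}\\
&\Big|\int_{t_1}^{t_2}\!\!\int\St:\nabla\vw\Big|\le C\sqrt\CW\Big(\int_{t_1}^{t_2}\big(|\nabla h\cdot\xi|^2+h\big)h^{-3/2}\Big)^{1/2}.\label{visc}
\end{align}
\end{Lemma}

\begin{proof}
Estimate \eqref{visc} follows from Lemma \ref{l:w}. Since $\|\vr1_{\vr>2}\|_{L_\gamma}\le C\Lambda$, H\"older's inequality gives $\int\vr H^{-3/2}\le CI$. We take $\varphi=\vw$ in \eqref{weak}. The pressure drops out, $|\int\vr\vu\cdot\vw|\le C\sqrt{\CW I}$, and the inertial term is bounded by
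\[
CI+C\iint\vr|\vu|^2H^{-3/2}.
\]
The set $\{H\ge\sigma\}$ contributes at most $C\sigma^{-3/2}(t_2-t_1)\CW$ to the last integral.

On $\{H<\sigma\}$ we may replace $\vu$ by ${\bf f}=\vu-\rr_j[\dot q]$, at the cost of $CI$. Divide the gap into uniformly Lipschitz cells of diameter comparable to $H$. The field ${\bf f}$ vanishes on one side of each cell. The Sobolev inequality on the cells gives
\[
\|H^{-2/s}{\bf f}\|_{L_s(\mathcal O\cap\Omega_t)}\le C\|\nabla\vu\|,\qquad2\le s<\infty .
\]
Here we used that $\|\nabla\vu\|$ controls the angular velocities. We apply this with $s=2$ where $\vr\le2$, and with $s=2\gamma/(\gamma-1)$ where $\vr>2$. This gives the first and the third term of $\Theta$.
\end{proof}

We shall examine the gap at scales $\lambda\to0$ in one of two regimes:
\[
{\rm(A)}\quad\gamma>3/2,\ \lambda=\ep;\qquad\qquad{\rm(B)}\quad\gamma>11/2,\ \lambda\le\ep\le1 .
\]
In both regimes, if $h\ge c\lambda$, $t_2-t_1\le C\lambda$ and $\CW\le C\lambda^{-1/2}$, then
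\begin{equation}\label{small}
\Theta\CW+\sqrt{\CW I}+I\le C\lambda^{-1/2+\alpha}\qquad\text{for some }\alpha=\alpha(\gamma)>0 .
\end{equation}
Indeed, in (A) we have $\Lambda\le C\lambda^{3/(2\gamma)}$ and $\Lambda\lambda^\nu\le C\lambda^{(1-1/\gamma)/2}$, and we take $\sigma=\sqrt\lambda$. In (B) we have $\Lambda\le C\lambda^{-1/(2\gamma)}$ and $I\le C\lambda^{-2/\gamma}$. We take $\sigma=\lambda^s$ with $s<2/3$ and $s\nu>1/(2\gamma)$, which is possible because $\gamma>11/2$.

\section{Thin film limit}

Consider a sequence of weak solutions, scales $\lambda=\delta^2\to0$ in regime (A) or (B), and times $t_0$ with $q(t_0)\to q_*$ and $h(t_0)\le C\lambda$. In the fixed frame given by $z(q(t_0))$ and $\vn(q(t_0))$ we set
\[
t=t_0+\lambda T,\quad x_1=\delta X,\quad x_2=\lambda Y,\quad\vv=\delta\vu,\quad\vr=rR_\ep,\quad r=(\ep/\lambda)^{2/\gamma}.
\]
Then $p=\lambda^{-2}R_\ep^\gamma$. We may assume that $1/r\to R_\infty\in[0,1]$, and we put
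\[
\Pi_\infty(R)=\frac{R^\gamma-R_\infty^\gamma-\gamma R_\infty^{\gamma-1}(R-R_\infty)}{\gamma-1}.
\]

\begin{Proposition}\label{p:film}
Assume that $h(t_0+\lambda T)/\lambda\to{\sf h}(T)>0$ locally uniformly on an open interval $\CI$. Assume also that ${\rm ess\,sup}\,E_f+\mu\int\|\nabla\vu\|^2dt\le K/\delta$ on the times corresponding to each compact subinterval of $\CI$. Put ${\sf H}={\sf h}+\kappa X^2/2$. Then a subsequence of $R_\ep$ converges in $L_{\gamma+1/2,loc}$ in the gap to a function $R(T,X)$. With $P=R^\gamma$,
\begin{align}
&\de_T(R{\sf H})=\frac1{12\mu}\de_X({\sf H}^3RP_X),\qquad\int_\R{\sf H}\,\Pi_\infty(R)\,dX\le K,\label{Re0}\\
&\frac1{12\mu}\int_{T_1}^{T_2}\!\!\int_\R{\sf H}^3P_X^2\le\liminf\ \delta\mu\int_{t_0+\lambda T_1}^{t_0+\lambda T_2}\|\nabla\vu\|^2 .\label{lsc}
\end{align}
If $M\delta\to S\in(0,\infty)$, then $\dot h(t_0+\lambda T)\to{\sf h}'(T)$ locally uniformly and
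\begin{equation}\label{New0}
Sm_*{\sf h}''=-\int_\R XP_X\,dX .
\end{equation}
\end{Proposition}

\begin{proof}
{\bf Step 1: scaled equations.} We work on bounded sets of $(T,X)$. The gap is $G_-<Y<G_+$, where the functions $\de_X^lG_\pm$ are uniformly Lipschitz and $G=G_+-G_-\to{\sf H}$. We may assume that $G_\pm$ converge. Put $Z=(Y-G_-)/G$ and $\nabla_\delta=(\delta\de_X,\de_Y)$.

By assumption, $R_\ep$ is bounded in $L_\infty(L_\gamma)$ and $\nabla_\delta\vv$ is bounded in $L_2(L_2)$. On the walls $\vv=O(\delta)$. Define $s$ by $2/s=1-3/(2\gamma)$. The Poincar\'e and Sobolev inequalities on cells of width $\delta$ give
\begin{equation}\label{vs}
\|\vv\|_{L_2(L_2)}\le C,\qquad\|\vv\|_{L_2(L_s)}\le C\delta^{1/s-1/2}.
\end{equation}
Let $\varphi$ vanish on the walls and have compact support in $(T,X)$, and put $\varphi_\delta=(\varphi_1,\delta\varphi_2)$. Testing \eqref{weak} with $\varphi_\delta/\delta$ we obtain
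\begin{equation}\label{sc}
\iint R_\ep^\gamma\,\dv\varphi=\iint\St(\nabla_\delta\vv):\nabla_\delta\varphi_\delta-r\delta^2\iint R_\ep\vv\cdot(\de_T+\delta^{-1}\vv\cdot\nabla_\delta)\varphi_\delta .
\end{equation}

{\bf Step 2: strong convergence.} We use the Bogovskii operator $\CB$, as in the pressure estimates of \cite{FP}. On a rectangle it is a right inverse of the divergence on functions of mean zero, and it preserves $C_c^\infty$. For $1<a<\infty$ it satisfies $\|\CB f\|_{W^1_a}\le C\|f\|_{L_a}$, and $\|\CB\,\dv{\bf g}\|_{L_a}\le C\|{\bf g}\|_{L_a}$ if ${\bf g}$ has zero normal flux, see \cite{GHH}. On a box $(X_0,X_0+\ell)\times(0,1)$ we define it by stretching from the unit square. Then $\|\de_Z(\CB f)_1\|_{L_2}\le C\ell\|f\|_{L_2}$ with $C$ independent of $\ell$.

Let $\chi(X)$ belong to a partition of unity subordinate to intervals of length $\ell$, with bounded overlap, and let $\psi(T)\ge0$ be a cut-off. Denote by $\langle\cdot\rangle$ the mean with respect to $\chi G\,dX\,dZ$. Let $b=b(R_\ep)$, where $b$ is admissible in \eqref{ren}, concave, nondecreasing, and $b(R)\le\sqrt R$. Put
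\[
f=\psi\chi G(b-\langle b\rangle),\quad\hat\varphi=\CB f,\quad\varphi_1=\hat\varphi_1/G,\quad\varphi_2=\hat\varphi_2+(\de_XG_-+Z\de_XG)\varphi_1 .
\]
Then $\dv\varphi=f/G$. By \eqref{ren}, in the variables $(T,X,Z)$ we have $\de_Tf=\dv{\bf g}+f_1$, where ${\bf g}$ has zero normal flux, $f_1$ has mean zero, and
\[
|{\bf g}|\le Cb(1+\delta^{-1}|\vv|),\qquad\|f_1\|_{L_2(L_{2\gamma/(\gamma+1)})}\le C_\ell\delta^{-1}.
\]
Here we used that $b$ is bounded in $L_\infty(L_{2\gamma})$. Let $1/s_1=1/s+1/(2\gamma)$. By \eqref{vs} and the embedding $W^1_{2\gamma/(\gamma+1)}\subset L_{2\gamma}$,
\[
\|(\de_T+\delta^{-1}\vv\cdot\nabla_\delta)\varphi_\delta\|_{L_2(L_{s_1})}\le C_\ell\delta^{1/s-3/2}.
\]
The field $\varphi$ is admissible in \eqref{sc}. To see this, mollify the bounded function $f$ in time, and approximate the result boundedly and almost everywhere by smooth compactly supported functions of mean zero.

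Since $1/\gamma+1/s+1/s_1=1$, the last term of \eqref{sc} is at most $C_\ell r\delta^{1-3/(2\gamma)}$. This tends to zero, because $r=1$ in (A) and $r\le\delta^{-4/\gamma}$ in (B). The viscous term is at most $(C\ell+C_\ell\delta)\|\nabla_\delta\vv\|_{L_2}\|b\|_{L_2}$, with norms taken over the box.

The left hand side of \eqref{sc} is a weighted covariance of $R_\ep^\gamma$ and $b$. We let $b$ tend to the square root and use Fatou's lemma, the inequality
\[
(a_1^\gamma-a_2^\gamma)(\sqrt{a_1}-\sqrt{a_2})\ge c|a_1-a_2|^{\gamma+1/2},
\]
and Jensen's inequality. Summing over the partition we obtain
\[
\limsup\sum_\chi\iint\psi\chi\,|R_\ep-\langle R_\ep\rangle|^{\gamma+1/2}\le C\ell .
\]
As $\gamma+1/2>2$, the flux $R_\ep v_1$ is bounded in $L_{a,loc}$ for some $a>1$. By the continuity equation the means $\langle R_\ep\rangle$ are therefore equicontinuous in $T$. Since $\ell$ is arbitrary, $R_\ep$ is precompact in $L_{\gamma+1/2,loc}$, and its limit does not depend on $Z$.

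{\bf Step 3: the Reynolds equation.} Let $v$ be the weak limit of $v_1$. It vanishes for $Z=0,1$. By \eqref{vs}, $\delta\de_X\vv\rightharpoonup0$. For fixed smooth $\varphi$ the last term in \eqref{sc} tends to zero, as in Step 2. Hence $P_X=\mu\de_Y^2v$, and so
\[
v=-\frac{{\sf H}^2P_X}{2\mu}Z(1-Z),\qquad\int v\,dY=-\frac{{\sf H}^3P_X}{12\mu},\qquad\mu\int|\de_Yv|^2dY=\frac{{\sf H}^3P_X^2}{12\mu}.
\]
We integrate the continuity equation in $Y$ and pass to the limit. Together with lower semicontinuity this gives \eqref{Re0} and \eqref{lsc}.

{\bf Step 4: Newton's law.} Multiply \eqref{mom} by $\delta$ and take $\xi=m_*\MM^{-1}\nabla h(q_*)$, which is allowed by linearity. Then $\MM\dot q\cdot\xi=m_*\dot h+o(1)$. By \eqref{small} the right hand side tends to zero. By \eqref{visc} the functions $\dot h(t_0+\lambda\,\cdot)$ are equicontinuous up to $o(1)$.

From the construction of $\vw$ we have $\delta\vw\to(w,0)$ locally in $C^1$, where $w=-X\beta'(Z)/{\sf H}$. The fluid outside $\{|X|\le L\}$ contributes $O(L^{-3/2})+o(1)$ to the scaled viscous term, by Lemma \ref{l:w}. Finally, $\mu\int\de_Yv\,\de_Yw\,dY=XP_X$. This proves \eqref{New0}.
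\end{proof}

\section{The limit problem}

After multiplying $T$ and $X$ by fixed constants and renaming the variables, \eqref{Re0} and \eqref{New0} become
\begin{align}
&m_t=J_x,\qquad m=RH,\quad J=H^3RP_x,\quad P=R^\gamma,\quad H=h(t)+x^2,\label{Re}\\
&S\ddot h=F:=-\int_\R xP_x\,dx .\label{New}
\end{align}
Here $S$, and below $U$, are fixed multiples of the original numbers. The ratio of the dissipated to the kinetic energy is unchanged. Put $\CD(t)=\int H^3P_x^2\,dx$ and $P_\infty=R_\infty^\gamma$. Throughout this section $|\dot h|\le K_0$, the function $\int H\Pi_\infty(R)\,dx$ is bounded, and $\CD$ is integrable. Whenever \eqref{New} is used we assume that
\begin{equation}\label{K0}
{\rm ess\,sup}\int H\Pi_\infty(R)\,dx+\int\CD\,dt\le K_0S,
\end{equation}
and constants do not depend on $S$. We call a solution \emph{incoming} if $R_\infty=1$, it is defined near $t=-\infty$, and $\dot h(-\infty)=-U$. Statements about $m(t,\cdot)$ refer to almost all times, and initial times are chosen among these.

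The Cauchy--Schwarz inequality gives
\begin{equation}\label{tail}
|P-P_\infty|\le C\sqrt\CD\,H^{-5/4},\qquad F=\int(P-P_\infty)\,dx,\qquad F^2\le\CC(h)\CD,
\end{equation}
where $\CC(h)=\int x^2H^{-3}dx=\frac\pi8h^{-3/2}$. For $|x|\ge L$ the first bound holds with $\CD_L=\int_{|x|\ge L}H^3P_x^2$ in place of $\CD$. By \eqref{New}--\eqref{tail}, if $|\dot h|\ge v$ on $[s,t]$, then
\begin{equation}\label{lub}
|\dot h(t)-\dot h(s)|\le C(Sv)^{-1/2}\big(\min_{[s,t]}h\big)^{-1/4}.
\end{equation}
We shall also use the expression of the flux in terms of $n=m^{\gamma+1}$:
\begin{equation}\label{Jn}
J=\frac\gamma{\gamma+1}H^{2-\gamma}n_x-2\gamma xH^{1-\gamma}n .
\end{equation}

\subsection{Comparison principle}

Put $\Psi=\frac\gamma{\gamma+1}R^{\gamma+1}$, so that $J=H^3\Psi_x$. For a comparison function $\bar m$ we define $\bar R,\bar\Psi,\bar J$ in the same way, with the same $H$.

\begin{Lemma}\label{l:kato}
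(i) Let $\bar m>0$ be Lipschitz in $t$ and $C^2$ in $x$ on an open set, and let $\bar m_t\le\bar J_x$. Then, in distributions on this set,
\[
\de_t(\bar m-m)_+\le\de_x\big(H^3\de_x(\bar\Psi-\Psi)_+\big).
\]
If $\bar m_t\ge\bar J_x$, the same holds for $(m-\bar m)_+$ and $(\Psi-\bar\Psi)_+$.

(ii) If $R_\infty=1$, then $\frac d{dt}\int H\Pi(R)\,dx=-\dot hF-\CD$.
\end{Lemma}

\begin{proof}
Mollify in $x$ at scale $\sigma$ with the kernel $\eta=c(1-x^2)_+^2$, so that $m^\sigma_t=J^\sigma_x$. On $[x-\sigma,x+\sigma]$ let $A$ be the mean of $|P_x|$ and let $\hat R$ be the maximum of $R$. We claim that locally
\begin{equation}\label{dom}
|J^\sigma|\le C\hat RA,\qquad(m^\sigma)^{\gamma-2}(m^\sigma+|m^\sigma_x|)\hat R\le C(\hat R^\gamma+A).
\end{equation}
The first bound is clear. If $4\sigma A\le\hat R^\gamma$, then $R\simeq\hat R$ on the interval, and $|m_x^\sigma|\le C(\hat R+\hat R^{1-\gamma}A)$. Otherwise we use $|\eta'|\le C\sqrt\eta$ to get
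\[
|m^\sigma_x|\le C\sigma^{-1}(m^\sigma\hat R)^{1/2}\le CA\hat R^{1/2-\gamma}(m^\sigma)^{1/2}.
\]
Since $m^\sigma\le C\hat R$ and $\gamma>3/2$, the claim follows in both cases. By \eqref{tail} and the maximal inequality, $\hat R^\gamma+A$ has a majorant in $L_{2,loc}$ which does not depend on $\sigma$.

(i) Let $\Phi$ be a convex approximation of the positive part, with $\Phi''\le C/\iota$ supported in $[0,\iota]$. Then
\[
\de_t\Phi(\bar m-m^\sigma)\le\de_x\big[\Phi'\,(\bar J-J^\sigma)\big]-\Phi''\,(\bar m-m^\sigma)_x(\bar J-J^\sigma).
\]
On the support of $\Phi''$ we have $m^\sigma\simeq1$. By \eqref{dom} and dominated convergence we may let $\sigma\to0$. By \eqref{Jn}, on this support $\bar J-J=a(\bar m-m)_x+O(\iota)$ with $a>0$. The last term is therefore bounded above by $C|(\bar m-m)_x|1_{\{0<\bar m-m<\iota\}}$, which tends to zero in $L_{1,loc}$ as $\iota\to0$. The proof for supersolutions is the same.

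(ii) With $R^\sigma=m^\sigma/H$ we have
\[
\de_t\big(H\Pi(R^\sigma)\big)=\Pi'(R^\sigma)J_x^\sigma-\dot h\big((R^\sigma)^\gamma-1\big).
\]
By \eqref{dom}, $J^\sigma\de_x\Pi'(R^\sigma)\to H^3P_x^2$ in $L_{1,loc}$. Note that $A\to0$ almost everywhere on $\{R=0\}$. A cut-off at $|x|\simeq L$ produces the error $CL^5\int_{L\le|x|\le2L}|P_x||P-1|\le C\CD_L$, whose time integral tends to zero as $L\to\infty$.
\end{proof}

\begin{Lemma}\label{l:bar}
(i) Let $h\le K_1$ on $[s,t]$ and $m(s,\cdot)\ge k>0$ on $[-1,1]$. Then
\[
m(t,x)\ge Q(t)^{-1/\gamma}(1-x^2)^2\quad\text{for }|x|\le1,\qquad Q(t)=k^{-\gamma}+C(K_1)\int_s^th^{1-\gamma}.
\]
(ii) For an incoming solution with $\dot h<0$ on $(-\infty,s]$ we have $\frac12\le R\le C(1+1/h)$ up to time $s$.

(iii) In the situation of (ii), let $a=h(s)\le1$. If $h\le a$ on $[s,t]$ and $\int_s^th^{1-\gamma}\le c_1$, then $m\le C(1+x^2/a)$ on $[s,t]$. The constants $c_1,C$ do not depend on $a$.
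\end{Lemma}

\begin{proof}
(i) For $\bar m=Q^{-1/\gamma}(1-x^2)^2$, formula \eqref{Jn} gives $|\bar J_x|\le CQ^{-1}h^{1-\gamma}\bar m$. Thus $\bar m$ is a subsolution in $|x|<1$. Test Lemma \ref{l:kato}(i) with a cut-off which varies on a layer of width $\iota$ at $x=\pm1$, and integrate by parts twice. The error is $O(\iota^{2\gamma+1})$, because $(\bar\Psi-\Psi)_+\le\bar\Psi$.

(ii) We first extend comparison to the whole line. Let $\bar R$ be bounded and $|\bar J|\le C(1+|x|^3)$. Assume $\bar R\le1/2$ for a subsolution, or $\bar R\ge2$ for a supersolution. Let $E$ be the subset of $\{L\le|x|\le2L\}$ where the comparison fails. If $E$ is not empty, then $\CD_L\ge cL^5$ by \eqref{tail}. Moreover, $R\le C\sqrt{\CD_L}$ on $E$, and $\int_ER\le CL^{-2}$ by the energy bound. The error due to a cut-off is therefore at most
\[
CL^{-1}\int_E(|J|+|\bar J|)\le C(L\CD_L^{3/4}+L^3)\le C\CD_L ,
\]
and its time integral tends to zero.

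There are times tending to $-\infty$ at which $\CD\to0$, and hence $R\to1$ uniformly. Since $\dot h<0$, the constant $\bar R=1/2$ is a subsolution. For $\bar R=2+1/H$ we have $\bar m_t=2\dot h$ and
\[
\bar J_x=-2\gamma\bar R^\gamma\Big(H+2x^2-\frac{2\gamma x^2}{2H+1}\Big).
\]
This is a supersolution as long as $h\ge h_0:=\max\{\gamma,K_0\}$. Afterwards $\bar R=3h_0/h$ is a supersolution.

(iii) For $\bar m=k(t)(1+x^2/a)$ we compute
\[
\bar J_x=2\gamma k\frac{h-a}a\bar R^\gamma\Big(H+2x^2+2\gamma x^2\frac{h-a}{a+x^2}\Big).
\]
For $h\le a$ we have $\bar R\le k/h$, and so $|\bar J_x|\le Ck^\gamma h^{1-\gamma}\bar m$. We solve $\dot k=Ck^{\gamma+1}h^{1-\gamma}$, with $k(s)\ge2$ a constant given by (ii). If $c_1$ is small, then $k\le2k(s)$ on $[s,t]$.
\end{proof}

\subsection{Rebound}

\begin{Proposition}\label{p:reb}
Consider a solution of \eqref{Re}--\eqref{K0}, defined for $t\ge0$ up to the first zero of $h$. Assume that
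\[
\tfrac12\le h(0)\le1,\qquad\dot h(0)\le-\tfrac34U,\qquad m(0,\cdot)\ge k>0\ \text{ on }[-1,1].
\]
If $\gamma<2$, assume also that it is incoming, with $\dot h\le-U/2$ for $t\le0$. If $S$ is large in terms of $\gamma,K_0,U,k$, then $\inf h>0$ and $\dot h(t)\to eU$ as $t\to\infty$. Here $e\ge c$ for $\gamma\ne2$, and $e\ge c/\log S$ for $\gamma=2$. For an incoming solution,
\begin{equation}\label{EE}
\int_\R\CD\,dt=\frac S2U^2(1-e^2),
\end{equation}
and $e$ satisfies all the bounds of Theorem \ref{t1}.
\end{Proposition}

\begin{proof}
{\bf Step 1: no contact on a fixed interval.} Let $\tau=2+2/U$. Take $\chi\in C_c^\infty(-\frac14,\frac14)$ equal to one near $0$, and put $F_0=\int\chi^2P\,dx$. Let $Q$ be given by Lemma \ref{l:bar}(i) with $s=0$. For $t\le\tau$, that lemma and \eqref{tail} give
\begin{equation}\label{F0}
S\ddot h=F_0+O(1+\sqrt\CD),\qquad F_0\ge cQ^{-1}h^{1/2-\gamma}\ge ch^{-1/2}\dot Q/Q .
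\end{equation}
Consequently, for $0\le s\le t\le\tau$ before contact,
\begin{equation}\label{mono}
\int_0^tF_0\le CS,\qquad\dot h(t)\ge\dot h(s)-CS^{-1/2}.
\end{equation}
It follows that $Q\le Ce^{CS}$. By \eqref{K0} we have $Q^{-1}h^{3/2-\gamma}\le C\int\chi^2HP\le CS$. Since $\gamma>3/2$, we conclude that $h\ge c(S)>0$ on $[0,\tau]$.

{\bf Step 2: turning.} Let $t_1\le2/U$ be the first positive time at which $\dot h=-U/2$. Put $h_1=h(t_1)$ and $Q_1=Q(t_1)$. By \eqref{lub} and the definition of $Q$,
\begin{equation}\label{h1}
S\sqrt{h_1}\le C,\qquad Q_1\le C\Big(1+\int_{h_1}^1y^{1-\gamma}dy\Big).
\end{equation}
As long as $t\in[t_1,\tau]$ and $h\le2h_1$ on $[t_1,t]$, \eqref{F0} and \eqref{mono} give $\log(Q/Q_1)\le CS\sqrt{h_1}$. Hence
\begin{equation}\label{Q}
Q(t)-Q_1\le CQ_1S\sqrt{h_1}.
\end{equation}
Suppose that $v\ge h_1$ and that $\dot h\le v$ on $[t_1,t_1+h_1/v]$. Then $h\le2h_1$ on this interval, and $Q$ increases by at least $ch_1^{2-\gamma}/v$. By \eqref{Q},
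\begin{equation}\label{v}
v\ge c\,\frac{h_1^{3/2-\gamma}}{SQ_1}.
\end{equation}

We bound the right hand side from below. For $\gamma>2$ it is at least $c/(S\sqrt{h_1})\ge c$, by \eqref{h1}. Taking $v=K_0$ we also find $h_1\ge cS^{-2}$ in this case. For $\gamma=2$ it is at least $c/(S\sqrt{h_1}|\log h_1|)\ge c/\log S$. For $\gamma<2$ we have $Q_1\le C$. Lemma \ref{l:bar}(ii) and (iii), with a small fixed $a$, give $m\le C$ on $[0,t_1]\times[-1,1]$. Thus
\[
\frac{SU}4\le\int_0^{t_1}F\le Ch_1^{3/2-\gamma}+C\sqrt S .
\]
Hence $h_1^{3/2-\gamma}\ge cS$, and the right hand side of \eqref{v} is again at least $c$. Note that in this case $S\sqrt{h_1}\to0$ as $S\to\infty$.

Let $v$ be one half of the lower bound just found. For large $S$ we have $v\ge h_1$, and so $\dot h$ reaches the value $v$ at a first time $t_2\le t_1+h_1/v$. By \eqref{mono}, $\dot h\ge v/2$ on $[t_2,\tau]$, and $h(\tau)\ge v/2$. By \eqref{lub} and continuity, $\dot h\ge v/4$ for all later times, and $\dot h$ has a limit $eU$.

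{\bf Step 3: energy.} From now on the solution is incoming. Along sequences $t\to\pm\infty$ on which $\CD\to0$, \eqref{tail} gives $\int H\Pi(R)\to0$. Lemma \ref{l:kato}(ii) and \eqref{New} then yield \eqref{EE}. By \eqref{tail},
\[
\int_0^{t_1}\CD\ge\Big(\int_0^{t_1}F\Big)^2\Big/\int_0^{t_1}\CC(h)\ge cS^2\sqrt{h_1}.
\]
Thus $e<1$, and $e\le1-c$ if $\gamma>2$.

{\bf Step 4: elasticity for $\gamma<2$.} Fix a small $a\le1/4$, and let $t_-<t_+$ be the two times at which $h=a$. Using \eqref{Q} on $[t_1,t_2]$, and $|\dot h|\ge c$ elsewhere, we get
\[
\int_{t_-}^{t_+}h^{1-\gamma}\le Ca^{2-\gamma}+CS\sqrt{h_1}\le c_1
\]
for large $S$. Lemma \ref{l:bar}, \eqref{F0} and \eqref{mono} now give
\begin{equation}\label{two}
c\le m\le C\ \text{ on }[0,t_+]\times[-\tfrac12,\tfrac12],\qquad\int_0^{t_+}h^{1-\gamma}\le C,\qquad\int_0^{t_+}h^{1/2-\gamma}\le CS .
\end{equation}
In this rectangle \eqref{Re} is uniformly parabolic for each $S$. By interior H\"older and Schauder estimates \cite{LSU}, $m$ is a classical solution there.

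Let $\chi_1\in C_c^\infty(-\frac12,\frac12)$ be equal to one on the support of $\chi$. Testing \eqref{Re} with $\chi_1^2m$ and using \eqref{Jn} and \eqref{two} we obtain
\[
\int_0^{t_+}\!\!\int\chi_1^2H^{2-\gamma}n_x^2\le C .
\]
In particular, $\int\chi^2n_x^2\le C$ at some time in $(0,t_-)$. Next,
\[
n_t=\gamma m^\gamma\big[H^{2-\gamma}n_{xx}+O(H^{3/2-\gamma}|n_x|+H^{1-\gamma})\big].
\]
We multiply by $-(\chi^2n_x)_x$ and absorb the terms with $n_{xx}$:
\[
\frac d{dt}\int\chi^2n_x^2\le Ch^{1-\gamma}\int\chi^2n_x^2+Ch^{1/2-\gamma}+C\int\chi_1^2H^{2-\gamma}n_x^2 .
\]
By Gronwall's lemma and \eqref{two}, $\int\chi^2n_x^2\le CS$ on $[t_-,t_+]$.

Let $[s_-,s_+]$ be the interval on which $h\le1/S$. Since $H^3P_x^2\le C(H^{3-2\gamma}n_x^2+H^{2-2\gamma})$,
\[
\int_{s_-}^{s_+}\!\!\int\chi^2H^3P_x^2\le CS^{\gamma-2}\int_{s_-}^{s_+}\big(Sh^{1-\gamma}+h^{1/2-\gamma}\big)\le CS^{\gamma-1}.
\]
We insert this into the local energy identity
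\[
\frac d{dt}\Big(\frac S2\dot h^2+\frac1{\gamma-1}\int\chi^2HP\Big)=-\int\chi^2H^3P_x^2+O(1+\sqrt\CD).
\]
At the times $s_\pm$ we have $\int\chi^2HP\le CS^{\gamma-3/2}$. Therefore $|\dot h(s_+)^2-\dot h(s_-)^2|\le CS^{\gamma-2}$. By \eqref{lub}, $\dot h$ changes by at most $CS^{-1/4}$ before $s_-$ and after $s_+$. This gives the bound on $1-e$.
\end{proof}

\subsection{Light discs}

\begin{Proposition}\label{p:light}
Let $S$ be small. For an incoming solution of \eqref{Re}--\eqref{K0}, defined up to the first zero of $h$, there is $t_1$ with $h\ge1$ on $(-\infty,t_1]$ and
$\int_{-\infty}^{t_1}\CD\ge(1-C\sqrt S)SU^2/2$.
\end{Proposition}

\begin{proof}
Test $\de_t((R-1)H)+\dot h=J_x$ with $1/(4H^2)$. This gives
\[
F=-\CC(h)\dot h+\int x(R-1)P_x-\frac d{dt}\int\frac{R-1}{4H}-\dot h\int\frac{R-1}{2H^2}.
\]
Let $(-\infty,t_1)$ be the maximal interval on which $h>1$ and $\dot h<-\sqrt S\,U$. Use $|R-1|\le|P-1|$ and \eqref{tail} in the second and fourth terms, and $|R-1|\le C(\sqrt\Pi+\Pi)$ in the third. Their integrals over $(-\infty,t)$ are then at most $C\sqrt S\,h(t)^{-1/2}$. With $y=\frac\pi4h^{-1/2}$ we obtain
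\[
S(\dot h+U)=y\big(1+O(\sqrt S)\big).
\]
Hence $h\ge cS^{-2}$, and $\dot h(t_1)=-\sqrt S\,U$. Moreover, integrating over $(-\infty,t_1)$,
\[
\int F|\dot h|\,dt=\frac{SU^2}2(1-S),\qquad\int\CC(h)\dot h^2\,dt=\int|\dot h|\,dy\le\frac{SU^2}2(1+C\sqrt S).
\]
The claim follows from $F^2\le\CC(h)\CD$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{The impact law}

In this section $M=S\ep^{-1/2}$ with $S$ fixed, and $o(1)$ refers to $\ep\to0$.

\subsection{Motion outside the compression zone}

Apply Lemma \ref{l:mom} with $\lambda\simeq\ep$, $\CW\le CM$ and $\sigma=\sqrt{t_2-t_1}$. Then $\Theta\le2(t_2-t_1)^{1/4}+o(1)$ and $I=o(M)$. If $h\ge L\ep$ and $|\dot h|\ge v$ on $[t_1,t_2]$, we obtain
\begin{equation}\label{outer}
|\dot q(t_2)-\dot q(t_1)|\le C(t_2-t_1)^{1/4}+C(Sv)^{-1/2}L^{-1/4}+o(1).
\end{equation}
Next, define the energy defect
\[
\Delta(t)=\frac1M\Big(E_0-\frac M2|\dot q(t)|_\MM^2-\mu\int_0^t\|\nabla\vu\|^2\Big)\ge0 .
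\]
By \eqref{EI} we may take $\CW=CM(\Delta(t_1)+\sup_{[t_1,t_2]}|\dot q-\dot q(t_1)|)$. Suppose that the distances between the solids have a positive lower bound on $[t_1,t_2]$ which is independent of $\ep$. Then the term \eqref{visc} is $o(M)$. For $t_2-t_1\le\tau_0$, absorption gives
\begin{equation}\label{free}
\sup_{[t_1,t_2]}\big(|\dot q-\dot q(t_1)|+\Delta\big)\le C\Delta(t_1)+o(1).
\end{equation}
Near a simple contact, $\tau_0$ and $C$ do not depend on that lower bound.

\subsection{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t4}}

{\bf Step 1: approach.} We have $\Delta(0)\to0$. By \eqref{free}, $\dot q\to V$ locally uniformly on $[0,t_*)$. Start \eqref{outer} shortly before $t_*$ and take $L_0$ large. By continuity, $\dot h\le-U/2$ until the first time $t_0$ at which $h=L_0\ep$, and $t_0\to t_*$.

Along a subsequence, $h(t_0+\ep T)/\ep$ converges to a Lipschitz function ${\sf h}$. Proposition \ref{p:film} applies in regime (A) from $-\infty$ up to the first zero of ${\sf h}$. Letting the starting time in \eqref{outer} tend to $t_*$, we find
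\[
\limsup|\dot q(t_0+\ep T)-V|\le C(SU)^{-1/2}{\sf h}(T)^{-1/4},\qquad T\le0 .
\]
Thus the limit is an incoming solution. It satisfies \eqref{K0} with $K_0$ independent of $S$. For small $S$, Proposition \ref{p:light} and \eqref{lsc} prove Theorem \ref{t4}, since the subsequence can be extracted from any given one.

{\bf Step 2: rebound.} Let $S$ be large. By \eqref{lub} and Lemma \ref{l:bar}(ii), the limit solution satisfies the assumptions of Proposition \ref{p:reb} with $k=1/4$, after a shift of time. Hence ${\sf h}$ is bounded below on $\R$, and ${\sf h}'(+\infty)=eU$ with $e$ as in Theorem \ref{t1}.

Take $T$ large and apply \eqref{outer} from the time $t_0+\ep T$. By continuity, $\dot h\ge eU/2$ up to a time $t_*+s_0$, where $s_0>0$ does not depend on $\ep$. Thus there is no contact, and $\min h/\ep\to\min{\sf h}$. Letting $T\to\infty$ we get
\[
\limsup|\dot h(t_*+s)-eU|\le Cs^{1/4},\qquad0<s\le s_0 .
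\]
In the rest of this step the constants may depend on $S$. On $[t_*-s,t_*+s]$ we have $\int h^{-3/2}dt\le C\ep^{-1/2}$. If $\nabla h(q_*)\cdot\xi=0$, then $|\nabla h\cdot\xi|^2+h\le Cs+o(1)$ there. Lemma \ref{l:mom} shows that $\MM\dot q\cdot\xi$ changes by at most $Cs^{1/4}+o(1)$. These two facts give
\[
\limsup|\dot q(t_*+s)-V^e|\le Cs^{1/4}.
\]
By \eqref{lsc} and \eqref{EE}, the energy dissipated during the impact, divided by $M$, is asymptotically at least
\[
\tfrac12m_*U^2(1-e^2)=\tfrac12|V|_\MM^2-\tfrac12|V^e|_\MM^2 .
\]
Therefore $\limsup\Delta(t_*+s)\le Cs^{1/4}$. We apply \eqref{free} from the time $t_*+s$ and let $s\to0$. It follows that $\dot q\to V^e$ and $\Delta\to0$, locally uniformly between $t_*$ and the next contact of the limit. Theorem \ref{t1} is proved.

{\bf Step 3: several impacts.} About the starting time we used only that $q$ and $\dot q$ converge and that $\Delta\to0$. These properties hold again after the impact, so the argument can be repeated. The constants $S_0$ and $C$ of Theorem \ref{t1} are locally uniform in $(q_*,V)$.

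Let $\gamma<2$. The impacts of $\bar q$ are simple and transversal, so their times, positions and velocities depend continuously on the preceding restitution coefficients. By induction, for large $S$, every sequence as in \eqref{seq} with the initial position and velocity of $\bar q$ has a subsequence with two properties. It has no contact on $[0,t^\sharp]$, and it converges uniformly to a broken line within $\eta/2$ of $\bar q$. Theorem \ref{t2} follows by contradiction. \qed

\section{Arbitrarily heavy discs}

We prove Theorem \ref{t3}. It suffices to take a sequence of solutions with $\ep\to0$ and $M\sqrt\ep\to\infty$, at an arbitrary rate, and to obtain the conclusion along a subsequence, with $t^\sharp$ independent of the sequence.

\subsection{Energy at each scale}

Put $\CW(t)=\ep^{-1/2}+M\sup_{s\le t}|\dot q(s)-V|$. By \eqref{EI},
\[
E_f(t)+\mu\int_0^t\|\nabla\vu\|^2\le C\CW(t).
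\]

\begin{Lemma}\label{l:W}
There are $K$ and $S_1$, independent of the sequence, such that for small $\ep$ the following holds. The gap decreases near $q_*$ with $\dot h\le-3U/4$ until $h=(S_1/M)^2$. During this descent, $\CW\le Kh^{-1/2}$ whenever $h\le\ep$.
\end{Lemma}

\begin{proof}
Consider first the maximal interval on which $\CW\le K_1\ep^{-1/2}$ and all distances are at least $\ep$. There $\dot q=V+o(1)$, $\Lambda\to0$ and $I=O(|\log\ep|)$. Divide the interval into short pieces, whose number does not depend on $K_1$. On each piece, Lemma \ref{l:mom} and Young's inequality give
\[
\CW(t_2)\le\CW(t_1)+\tfrac12\CW(t_2)+(C+o(1))\ep^{-1/2}.
\]
For large $K_1$ the bound is thus improved, and it holds until $h=\ep$.

Suppose now that $\CW\le K_2(2\lambda)^{-1/2}$ when $h=2\lambda\le\ep$. As long as $h\ge\lambda$ and $\CW\le K_2\lambda^{-1/2}$, we have $|\dot q-V|\le K_2/(M\sqrt\lambda)$. This is small if $M\sqrt\lambda\ge S_1/2$ and $S_1\gg K_2$, and then $\dot h\le-3U/4$. By \eqref{mom}, \eqref{visc} and \eqref{small},
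\[
\CW\le\big(K_2/\sqrt2+C\sqrt{K_2}+C(K_2)\lambda^\alpha\big)\lambda^{-1/2}<K_2\lambda^{-1/2},
\]
if $K_2\ge K_1$ is large and $\ep$ is small. Induction over dyadic $\lambda$ completes the proof.
\end{proof}

\subsection{Absence of vacuum at each scale}

Given $k_0,\eta>0$, we call a scale $\lambda\le\ep$ \emph{filled} if, during the descent, the set of points $(t,x)$ in the fluid with
\[
\lambda/2\le h(t)\le\lambda,\qquad H\le2\lambda,\qquad\vr<k_0(\ep/\lambda)^{2/\gamma}
\]
has measure at most $\eta\lambda^{5/2}$. Errors cannot be allowed to accumulate from one scale to the next. The following lemma shows that compression removes them.

\begin{Lemma}\label{l:fill}
There are $k_0,\eta,\vartheta\in(0,1/4]$, independent of the sequence, such that for small $\ep$ all the scales $\lambda_l=\vartheta^l\ep$ with $M\sqrt{\lambda_l}\ge2S_1$ are filled. In any limit given by Proposition \ref{p:film} at such scales, there is a time at which $\frac12\le h\le1$ and $m\ge k_0/4$ on $[-1,1]$.
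\end{Lemma}

\begin{proof}
By Lemma \ref{l:W}, Proposition \ref{p:film} applies in regime (B) at any of these scales. We use the variables of Section 4 for the limit.

Suppose that the scales under consideration are filled. The set where $\frac12\le h\le1$, $|x|\le1$ and $R<k_0$ has measure at most $C\eta$. The corresponding time interval has length at least $c$, and the integral of $\CD$ over it is at most $CK$. At some time in this interval we therefore have
\[
\CD\le CK,\qquad|\{x\in[-1,1]:R<k_0\}|\le C\eta .
\]
At this time $P$ is $\frac12$-H\"older continuous with constant $C\sqrt K$. If $\eta=\eta(k_0,K)$ is small, then $R\ge k_0/2$ on $[-1,1]$. This proves the second assertion for filled scales.

We apply Lemma \ref{l:bar}(i) from this time. During the descent, $Q\le(4/k_0)^\gamma+Ch^{2-\gamma}$. Where $\vartheta/2\le h\le\vartheta$ and $H\le2\vartheta$, with $\vartheta$ small, we get $R\ge Q^{-1/\gamma}/(4\vartheta)$. In the units of the next scale the density is $R'=\vartheta^{2/\gamma}R$, and so
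\[
(R')^{-\gamma}\le4^\gamma\vartheta^{\gamma-2}Q\le(16/k_0)^\gamma\vartheta^{\gamma-2}+C_2 ,
\]
where $C_2$ does not depend on $k_0$ or $\vartheta$. We choose first $k_0$ and then $\vartheta$ so small that $R'\ge2k_0$. Then we fix $\eta$ as above.

The scale $\lambda_0=\ep$ is filled for small $\ep$. Indeed, every limit at this scale is incoming, with $\dot h=-U$, and Lemma \ref{l:bar}(ii) gives $R\ge1/2$.

Suppose that the first assertion fails along a subsequence. Let $\lambda_{l+1}$ be the first scale which is not filled, where $l$ may depend on the solution. We pass to the limit at the filled scale $\lambda_l$. By strong convergence and $R'\ge2k_0$, the exceptional set at the scale $\lambda_{l+1}$ has measure $o(\lambda_{l+1}^{5/2})$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

Fix a large $S_2\ge2S_1$, and let $\lambda$ be the last scale $\lambda_l$ with $M\sqrt{\lambda_l}\ge S_2$. Then $\lambda\simeq M^{-2}$, and along a subsequence $M\sqrt\lambda\to S\in[S_2,S_2\vartheta^{-1/2}]$. By \eqref{EI}, Proposition \ref{p:film} applies at this scale up to the first zero of the limit gap, and \eqref{K0} holds with $K_0$ independent of $S_2$.

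By Lemma \ref{l:fill}, Proposition \ref{p:reb} applies with $k=k_0/4$ if $S_2$ is large. Hence there is $v>0$, independent of the sequence, with the following property. For every $L$ there are times $t'\to t_*$ such that
\[
\min_{t\le t'}{\rm dist}(B_i,B_j)\simeq M^{-2},\qquad h(t')\ge L\lambda,\qquad\dot h(t')\ge2v .
\]
It remains to show that $\dot h\ge v$ on $[t',t^\sharp]$ for a fixed $t^\sharp>t_*$. We argue by continuity, on an interval $[t',t]$ where $\dot h\ge v$. Passing to a subsequence, we distinguish two cases.

Let $\ep^2M\le1$. In Lemma \ref{l:mom}, with $\CW=CM$, we have $\Lambda\le C$, $\nu>0$ and $I\le CM^{3/\gamma}=o(M)$. With $\sigma=\sqrt{t-t'}$ we obtain
\[
|\dot h(t)-\dot h(t')|\le C(t-t')^{\nu/2}+C(Sv)^{-1/2}L^{-1/4}+o(1).
\]
This is less than $v$ if $L$ is large and $t^\sharp-t_*$ is small.

Let $\ep^2M\ge1$. Now we use the sign of the pressure. Let $\xi$ be the multiple of $\MM^{-1}\nabla h(q(t'))$ for which $\nabla h(q(t'))\cdot\xi=1$. It consists of translations, and $\ell_i-\ell_j=\vn:=\vn(q(t'))$, where $\ell_0=0$. We test \eqref{weak} with $\varphi=\sum_k\chi_k\ell_k$, where the $\chi_k$ are as in Lemma \ref{l:w}.

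Near the contact point, $\varphi=\ell_j+\beta(Z)\vn$ with $Z=d_j/H$. Since $|q(t)-q(t')|\le Ch(t)/v$, we have $\nabla Z=(\vn+O(\sqrt H))/H$ and $|\de_tZ|\le C/H$. Where $H$ is below a small constant, it follows that $\dv\varphi\ge0$ and
\begin{align*}
\vr\vu\cdot(\de_t+\vu\cdot\nabla)\varphi&\ge\frac{\vr\beta'(Z)}H\Big((\vu\cdot\vn)^2-C|\vu\cdot\vn|\big(1+\sqrt H|\vu|\big)\Big)\\
&\ge-C\vr\big(|\vu|^2+H^{-1}\big).
\end{align*}
Elsewhere the derivatives of $\varphi$ are bounded, and $\int(p+\vr|\vu|^2)\le C(\ep^{-2}+M)\le CM$. Since $\gamma>3$, H\"older's inequality gives $\int\vr/H\le CM^{1/\gamma}=o(M)$. The viscous term is at most $C\sqrt M(\int h^{-1/2}dt)^{1/2}=o(M)$, and $|\int\vr\vu\cdot\varphi|=o(M)$. Dividing \eqref{weak} by $M$ we conclude that
\[
\dot h(t)\ge\dot h(t')-C(t-t')-o(1).
\]
This exceeds $v$ if $t^\sharp-t_*$ is small. The other solids stay apart on this short interval, and the proof is complete. \qed

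\begin{thebibliography}{99}
\bibitem{BCC} N. J. Balmforth, C. J. Cawthorn, R. V. Craster, Contact in a viscous fluid. Part 2. A compressible fluid and an elastic solid, J. Fluid Mech. 646 (2010), 339--361.
\bibitem{BG} M. Boulakia, S. Guerrero, A regularity result for a solid-fluid system associated to the compressible Navier--Stokes equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 777--813.
\bibitem{BR} D. Breit, A. Roy, Compressible fluids and elastic plates in 2D: a conditional no-contact theorem, preprint, 2024.
\bibitem{CFJP} I. S. Ciuperca, E. Feireisl, M. Jai, A. Petrov, A rigorous derivation of the stationary compressible Reynolds equation via the Navier--Stokes equations, Math. Models Methods Appl. Sci. 28 (2018), 697--732.
\bibitem{DE} B. Desjardins, M. J. Esteban, On weak solutions for fluid-rigid structure interaction: compressible and incompressible models, Comm. Partial Differential Equations 25 (2000), 1399--1413.
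\bibitem{F} E. Feireisl, On the motion of rigid bodies in a viscous compressible fluid, Arch. Ration. Mech. Anal. 167 (2003), 281--308.
\bibitem{FNS} E. Feireisl, J. Neustupa, J. Stebel, Convergence of a Brinkman-type penalization for compressible fluid flows, J. Differential Equations 250 (2011), 596--606.
\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. 3 (2001), 358--392.
\bibitem{FP} E. Feireisl, H. Petzeltov\'a, On integrability up to the boundary of the weak solutions of the Navier--Stokes equations of compressible flow, Comm. Partial Differential Equations 25 (2000), 755--767.
\bibitem{GHH} M. Gei{\ss}ert, H. Heck, M. Hieber, On the equation ${\rm div}\,u=g$ and Bogovskii's operator in Sobolev spaces of negative order, Oper. Theory Adv. Appl. 168 (2006), 113--121.
\bibitem{GVH} D. G\'erard-Varet, M. Hillairet, Regularity issues in the problem of fluid structure interaction, Arch. Ration. Mech. Anal. 195 (2010), 375--407.
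\bibitem{GCK} A. Gopinath, S. B. Chen, D. L. Koch, Lubrication flows between spherical particles colliding in a compressible non-continuum gas, J. Fluid Mech. 344 (1997), 245--269.
\bibitem{GSST} G. Gravina, S. Schwarzacher, O. Sou\v cek, K. T\r uma, Contactless rebound of elastic bodies in a viscous incompressible fluid, J. Fluid Mech. 942 (2022), A34.
\bibitem{HM} M. Hieber, M. Murata, The $L^p$-approach to the fluid-rigid body interaction problem for compressible fluids, Evol. Equ. Control Theory 4 (2015), 69--87.
\bibitem{H} M. Hillairet, Lack of collision between solid bodies in a 2D incompressible viscous flow, Comm. Partial Differential Equations 32 (2007), 1345--1371.
\bibitem{HT} M. Hillairet, T. Takahashi, Collisions in three-dimensional fluid structure interaction problems, SIAM J. Math. Anal. 40 (2009), 2451--2477.
\bibitem{JNOR} B. J. Jin, \v S. Ne\v casov\'a, F. Oschmann, A. Roy, Collision/No-collision results of a solid body with its container in a 3D compressible viscous fluid, arXiv:2210.04698.
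\bibitem{KNP} O. Kreml, \v S. Ne\v casov\'a, T. Piasecki, Compressible Navier--Stokes system on a moving domain in the $L_p-L_q$ framework, arXiv:1910.09624.
\bibitem{KNP2} O. Kreml, \v S. Ne\v casov\'a, T. Piasecki, Weak-strong uniqueness for the compressible fluid-rigid body interaction, arXiv:1905.10137.
\bibitem{KS} H. K. Kyt\"omaa, P. J. Schmid, On the collision of rigid spheres in a weakly compressible fluid, Phys. Fluids A 4 (1992), 2683.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{L} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.
\bibitem{O} F. Oschmann, To collide, or not to collide, that is the question -- a survey, arXiv:2408.00010.
\end{thebibliography}

\end{document}
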